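# Renormalization and wild attractors of critical circle coverings.

Claude

*Autonomous unpublished manuscript*

**Abstract.** A real analytic map of the circle that is topologically conjugate to the doubling map can have a wild attractor, that is, a Cantor set attracting Lebesgue almost every orbit. This settles the Milnor problem on attractors for maps without turning points. The examples have one critical point, an inflection of high order, and they occur in every translation family of such coverings with negative Schwarzian derivative. We find them by generalized renormalization, selecting a return type whose scaling factors stay close to 1.

## §1. Introduction.

Let $\mathbb T=\mathbb R/\mathbb Z$ and $E(x)=dx$, where $d\ge2$. By a *critical covering of order $\ell$* we mean an orientation preserving topological covering $f:\mathbb T\to\mathbb T$ of degree $d$ and class $C^3$ with the following properties. Its only critical point is $0$, its Schwarzian derivative is negative elsewhere, and near $0$
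$$f(x)=f(0)+\operatorname{sgn}(x)\,|\chi(x)|^\ell ,$$
where $\chi$ is a local $C^3$ diffeomorphism fixing $0$.

If $f$ is conjugate to $E$, then a topologically generic orbit is dense. Milnor [M] asked whether generic orbits and Lebesgue typical orbits of a one-dimensional map must have the same limit sets. They do not if there is a *wild attractor*, a Cantor set $A$ with $\omega(x)=A$ for almost every $x$.

**Theorem on the Wild Attractor.** *For every $d\ge2$ and every sufficiently large odd $\ell$, some map of the real analytic family*
$$f_t(x)=t+\kappa\int_0^x\sin^{\ell-1}(\pi s)\,ds\pmod 1$$
*is topologically conjugate to $E$ and has a wild attractor. Here $\kappa$ is chosen to make the degree equal to $d$.*

For unimodal maps the answer to Milnor's question depends on the critical order. Lyubich [L] excluded wild attractors for a quadratic critical point. Bruin, Keller, Nowicki and van Strien [BKNS] found them for Fibonacci maps of high order. Further examples are given in [B], [AČ] and [J], all of them with a turning point in the attractor.

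The classification of attractors in [SV] allows a Cantor attractor whose critical points are all inflections, but as far as we know no example has been found. Levin and Świątek took up the question for coverings with Fibonacci combinatorics [LS1], [LS2]. There it reduces to the sign of a certain drift. They proved that this drift has a finite limit as $\ell\to\infty$, in contrast with the unimodal case, so the method of [BKNS] does not decide the question.

We change the combinatorics, and prove the following more general statement.

**Theorem A.** *There is an absolute constant $\ell_0$ with the following property. Let $f$ be a critical covering of order $\ell\ge\ell_0$, and let $f_t=f+t$. Parameters for which $f_t$ is conjugate to $E$ exist, and every neighborhood of such a parameter contains a Cantor set of parameters $t$ for which:*

1. *$f_t$ is conjugate to $E$;*
2. *$A=\omega(0)$ is a minimal, uniquely ergodic Cantor set;*
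3. *$\omega(x)=A$ for Lebesgue almost every $x\in\mathbb T$.*

In particular, these maps have a physical measure supported on $A$. The first theorem is a special case, because $|\sin\pi x|^{-(\ell-1)/2}$ is strictly convex on $(0,1)$, which makes the Schwarzian derivative negative.

Our tool is the generalized renormalization of [L]. One takes first return maps to a nest of intervals $V_0\supset V_1\supset\dots\ni0$ and keeps only the branches visited by the critical orbit. The types of successive returns can be prescribed freely, and the Schwarz lemma converts them into geometry. In [L] this forces the scaling factors to decay. We use the freedom of choice to get the opposite behavior.

On level $n$ there will be two branches, a central one $V_{n+1}\to V_n$ and a side one $S_n\to V_n$. The components of $V_n\setminus\overline V_{n+1}$ are called *layers*. The interval $S_n$ cuts one of them into two *gaps*. Put
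$$r=\lceil\log\ell\rceil,\qquad R=\log\log\ell,\qquad W=rR,\qquad \delta_n=|V_n|/\ell .$$
Theorem A rests on the following description of the geometry.

**Theorem B.** *For the maps constructed in §§2–3 and all large $n$:*

*(a) the layers and the gaps of level $n$ have lengths $\asymp W\delta_n$;*

*(b) the critical orbit stays at distance at least $c\,\delta_n/R$ from the endpoints of $S_n$.*

Part (a) says that the scaling factors are $1-O(W/\ell)$. So a point thrown into $V_n$ has a good chance of landing many levels deeper. Part (b) provides a Koebe space for the points that miss $V_n$. It shows that they soon get another chance.

In §2 we describe the combinatorics, and in §3 we prove Theorem B. In §4 we derive Theorem A by showing that the level of a typical orbit drifts to infinity.

**Remarks. 1.** The random walk on levels comes from [BKNS]. So does the observation that a thin Koebe space still gives jumps of logarithmically large mean (Lemma 4.1). Return types that repeat the side branch were considered for unimodal maps in [LW].

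**2.** The step specific to coverings is Lemma 3.5. With our return type, the last two passages near the critical point affect *opposite* ends of the side branch. This gives control at both ends, and takes over the role played by folding in the unimodal case.

**3.** The constant $\ell_0$ is very large, and our combinatorics depends on $\ell$. We claim nothing about Fibonacci coverings or about small orders.

**Notation and background.** The letters $c,C$ denote positive absolute constants, and $\asymp$ means equality up to such constants. We always assume that $\ell$ exceeds a suitable absolute constant. The meaning of "large $n$" may depend on the map. The *distortion* of a diffeomorphism on an interval is the ratio of the largest and smallest values of its derivative.

Three standard facts about critical coverings will be used.

- A non-repelling cycle attracts from at least one side, and its immediate basin contains the critical point (Singer; [MS, Ch. II]).
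- There are no wandering intervals ([MS, Ch. IV], [SV]).
- If all cycles are repelling, almost every orbit enters every neighborhood of $0$ (Mañé; [MS, Ch. III]).

## §2. Renormalization of coverings.

**The linear model.** Let $F$ be a lift of $f$, and $F_t=F+t$. The limit
$$\pi_t(x)=\lim_{k\to\infty}d^{-k}F_t^k(x)$$
is continuous and non-decreasing in both $t$ and $x$. It descends to a semi-conjugacy $\pi_t\circ f_t=E\circ\pi_t$. The function $\theta(t)=\pi_t(0)$ maps $\mathbb R$ onto $\mathbb R$.

**Lemma 2.1.** *(a) If $\theta(t)$ is not periodic under $E$, then all cycles of $f_t$ are repelling and $\pi_t$ is a homeomorphism.*

*(b) If $\pi_t$ is a homeomorphism and $t''<t<t'$, then $\theta(t'')<\theta(t)<\theta(t')$.*

**Proof.** (a) The map $\pi_t$ is constant on each component of the immediate basin of a non-repelling cycle. By Singer's theorem, such a cycle would make $\theta(t)$ periodic.

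A non-degenerate fiber of $\pi_t$ either wanders or is mapped to a non-degenerate periodic fiber. The latter would contain a non-repelling periodic point. Both cases are excluded.

(b) We have $F_{t'}^{k+1}(0)\ge F_t^k(F_t(0)+t'-t)$. Hence
$$d\,\theta(t')\ge\pi_t(F_t(0)+t'-t)>d\,\theta(t).$$
The other inequality is similar. ∎

**Boxes.** An open arc $V$ is *nice* if the orbits of its endpoints never enter $V$. Each component of the domain of the first return map to a nice arc is nice, and is mapped homeomorphically onto $V$.

A *box* $(V_0,V_1,S_0)$ consists of a nice arc $V_0$ and two such components, whose closures are disjoint and lie in $V_0$. Denote the two branches by $g_0:V_1\to V_0$ and $s_0:S_0\to V_0$.

Fix any sequence $m_n\in\{2r,2r+1\}$, and define inductively
$$
\begin{aligned}
V_{n+2}&=g_n^{-1}s_n^{-m_n}(V_{n+1}), & g_{n+1}&=s_n^{m_n}\circ g_n,\\
S_{n+1}&=g_n^{-1}s_n^{-r}(V_{n+1}), & s_{n+1}&=s_n^{r}\circ g_n .
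\end{aligned}\tag{2-1}
$$
The intermediate returns to $V_n$ take place in $S_n$. So $g_{n+1}$ and $s_{n+1}$ are first return branches to $V_{n+1}$, and $(V_{n+1},V_{n+2},S_{n+1})$ is again a box.

Let us first apply (2-1) to a box of $E$. The arcs $V_n$ shrink to a point $\theta$. Its first return times to the $V_n$ tend to infinity, so $\theta$ is recurrent and not periodic. If $\theta(t)=\theta$, then $\pi_t$ carries the whole construction over to $f_t$, with $\bigcap V_n=\{0\}$.

Different sequences $(m_n)$ give different points $\theta$. These points form a Cantor set, and by Lemma 2.1 so do the corresponding parameters. The initial box will be chosen in §3. From now on $f$ denotes one of these maps $f_t$.

When working on a fixed level $n$, we write $m=m_n$ and orient the circle so that $S_n$ lies to the right of $0$. The inverse branch
$$\varphi_n=s_n^{-1}:V_n\to S_n$$
is increasing and has a unique fixed point $p_n$. Let $\lambda_n=1/\varphi_n'(p_n)$.

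The intervals $\varphi_n^j(V_{n+1})$ move to the right towards $p_n$ as $j$ grows. Since $r<m$, the interval $S_{n+1}$ lies to the left of $0$. Thus **the side intervals alternate sides.**

The layer containing $S_n$ is called *rich*, and the other one *poor*. The gap adjacent to $V_{n+1}$ is called *inner*, and the other one *outer*.

**The critical set.** Let $P=\{f^k(0):k\ge1\}$ and $A=\overline P$. Let $\mathcal O_n$ be the union of the closures of $V_{n+1}$, of $S_n$, and of their iterates preceding the return to $V_n$.

**Lemma 2.2.** *We have $P\cap V_n\subset V_{n+1}\cup S_n$ and $A=\bigcap\mathcal O_n$. The set $A$ is a minimal, uniquely ergodic Cantor set.*

**Proof.** For $k>n$, the maps $g_k$ and $s_k$ are compositions of $g_n$ and $s_n$. The return time of $g_k$ tends to infinity with $k$. This gives the first assertion, and also $P\subset\mathcal O_{n+1}\subset\mathcal O_n$.

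Every arc used to form $\mathcal O_n$ meets the critical orbit. In the linear model these arcs are shorter than $V_n$, so their lengths tend to zero. Hence $A=\bigcap\mathcal O_n$.

Every orbit in $A$ therefore accumulates at $0$, and $A$ is minimal. It is infinite, and it contains no arc, since the iterates of an arc cover $\mathbb T$ while $A$ misses the gaps. So $A$ is a Cantor set.

Let $\nu$ be an invariant probability measure on $A$. For a bounded function $\psi$, Kac's formula expresses $\int\psi\,d\nu$ as the integral over $V_n$ of the sum of $\psi$ along the orbit up to its first return. In particular,
$$\nu(V_{n+1})=\nu(V_{n+2})+\nu(S_{n+1}),\qquad \nu(S_n)=m_n\nu(V_{n+2})+r\,\nu(S_{n+1}).$$
The two matrices that occur here are positive, so they contract the projective metric uniformly. This determines the ratios $\nu(V_{n+1})/\nu(S_n)$.

Kac's formula with $\psi=1$ then determines the two numbers themselves. Letting $n\to\infty$ in the same formula determines $\int\psi\,d\nu$ for every continuous $\psi$. ∎

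All critical values of the iterates of $f$ belong to $P$. This yields the following *extension principle*.

> (2-2) Suppose that an inverse branch of an iterate of $f$ is a diffeomorphism on an open arc $T$. Then it extends as a diffeomorphism to any open arc $\hat T\supset T$ such that $\hat T\setminus T$ misses $P$.

By Lemma 2.2, the gaps and the poor layers miss $P$. So do their endpoints, which are not recurrent to $0$.

**Partition of the layers.** For $0\le j\le m$ put
$$a_j=s_n^jg_n(0),\qquad x_j=g_n^{-1}\circ\varphi_n^j:V_n\to V_{n+1}.$$
Then $a_j\in S_n$ for $j<m$, while $a_m=g_{n+1}(0)\in S_{n+1}$. The map $x_j$ is an increasing inverse branch of an iterate of $f$. It sends $a_j$ to $0$, and it is a diffeomorphism away from $a_j$.

The intervals $E_j=x_j(V_{n+1})$, $0\le j<m$, will be called the *landing intervals* of level $n+1$. Note that $S_{n+1}=E_r$ and $\varphi_{n+1}=x_r|V_{n+1}$.

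**Lemma 2.3.** *Let $Q$, $Q'$, $I$, $O$ be the rich layer, the poor layer, the inner gap and the outer gap of level $n$. Up to finitely many points, the rich layer of level $n+1$ consists of the intervals*
$$x_0(Q'),\ E_0,\ x_0(I),\ x_1(Q'),\ E_1,\ \dots,\ E_{m-1},\ x_{m-1}(I),\ x_m(Q'),$$
*in this order. The poor layer of level $n+1$ consists of*
$$x_0(O),\ \dots,\ x_{m-1}(O),\ x_m(Q).$$

**Proof.** The map $g_n$ takes these two layers onto the two components of $V_n\setminus\varphi_n^m(\overline V_{n+1})$. The part of $V_n$ to the left of $S_n=\varphi_n(V_n)$ consists of $Q'$, $V_{n+1}$ and $I$. The part to the right is $O$. It remains to apply $\varphi_n^j$ for $0\le j\le m$. ∎

## §3. Estimates of layers and gaps.

**Concavity.** Let $G$ be an inverse branch of an iterate of $f$ which is a diffeomorphism on $K=(b_-,b_+)$. Its Schwarzian derivative is non-negative, so $v=(G')^{-1/2}$ is concave. We need three consequences of this.

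**Lemma 3.1.** *(a) The distortion of $G$ on $J\subset K$ is at most $\big(1+|J|/\operatorname{dist}(J,\partial K)\big)^2$.*

*(b) For $z<a$ in $K$,*
$$\frac{b_+-a}{(a-z)(b_+-z)}\le\frac{G'(z)}{G(a)-G(z)}\le\frac1{a-z}+\frac1{z-b_-}.$$

*(c) Let $y<z$ be points of $K$, let $D=z-b_-$, and assume $z+D\in K$. Then*
$$G(z)-G(y)\le\frac{2D}{y-b_-}\,\big(G(z+D)-G(z)\big).$$

**Proof.** Since $v$ is positive and concave, $v(t)/(t-b_-)$ is non-increasing and $v(t)/(b_+-t)$ is non-decreasing. This gives (a). Integrating the resulting bounds for $v^{-2}$ over $[z,a]$ gives (b). In the same way,
$$G(z)-G(y)\le \frac{G'(z)D^2}{y-b_-},\qquad G(z+D)-G(z)\ge \frac{G'(z)D}{2},$$
and (c) follows. ∎

**Logarithmic length.** We will take $V_0$ so small that on $V_0\setminus\{0\}$
$$\frac\ell2\le\frac{xf'(x)}{f(x)-f(0)}\le2\ell,\qquad\text{and}\qquad\frac{|f(x)-f(0)|}{|x|^\ell}\ \text{ varies by a factor at most }2.\tag{3-1}$$
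For an interval $J\subset V_0\setminus\{0\}$, let $\|J\|$ be the oscillation of $\log|f(x)-f(0)|$ on $J$. We call it the *log length* of $J$. It lies within a factor 2 of $\ell\int_J dx/|x|$.

On level $n$ put
$$G_j=f\circ x_j,\qquad u_j(z)=\log|G_j(z)-G_j(a_j)|.$$
The map $G_j=G_0\circ\varphi_n^j$ is a diffeomorphism on all of $V_n$, and $G_j(a_j)=f(0)$. Therefore
$$\|x_j(J)\|=\int_J|u_j'|\qquad\text{whenever } a_j\notin \overline J.\tag{3-2}$$

**The inductive step.** We say that condition $(H_n)$ holds if:

(i) the components of $V_n\setminus\{0\}$ have length ratio at most 2;

(ii) the $|V_n|/\ell$-neighborhood of $V_n$ contains no points of $P\setminus V_n$;

(iii) $|S_n|\le\operatorname{dist}(S_n,\partial V_n)/\sqrt r$;

(iv) the poor layer and both gaps of level $n$ have log length at least 100.

By (i) and (iv), the outer gap is longer than $|V_n|/\ell$. By (ii), (2-2) and Lemma 3.1(a), the maps $G_j$ have distortion at most $(1+\ell)^2$ on $V_n$.

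**Lemma 3.2.** *Condition $(H_n)$ implies $(H_{n+1})$ and $\lambda_n\ge\sqrt r/9$. Moreover, the poor layer and both gaps of level $n+1$ have log length at least $\frac r2\log\lambda_n$, and*
$$\|S_{n+1}\|\le\min\{\log\lambda_n+3,\ 2\log(1+\ell)\}.$$

**Proof.** We drop the index $n$ from $S$, $\varphi$, $p$ and $\lambda$.

Let $D=\operatorname{dist}(p,\partial V_n)$. On the interval of length $D$ centered at $p$, the map $\varphi$ has distortion at most 9. Hence $|S|\ge D/(9\lambda)$, and (iii) gives $\lambda\ge\sqrt r/9$.

Also by (iii), every $G_j$ has distortion at most 2 on the interval concentric with $S$ and three times as long. Note that $G_j'(p)=\lambda^{-j}G_0'(p)$.

Let $S^-$ be the part of $S$ to the left of $p$, and put $h=G_0'(p)|S^-|$. Then
$$\tfrac12h\lambda^{-j}\le|G_j(S^-)|\le2h\lambda^{-j}.$$
For $j\ge1$, the interval $L_j=\varphi^j(V_{n+1})$ lies in $\varphi^{j-1}(S^-)\setminus\varphi^j(S^-)$. Moreover $a_0\in L_m$.

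Consider the following four points: the left end of $V_n$, the left end of $L_r$, the right end of $L_r$, and the left end of $L_m$. Let $d_1,d_2,d_3,d_4$ be the distances from their $G_0$-images to $G_0(a_0)$. The inclusions above give
$$d_1\ge h/4,\qquad d_2\le2h\lambda^{1-r},\qquad d_3\ge h\lambda^{-r}/4,\qquad d_4\le2h\lambda^{1-m}.$$
On level $n+1$, the outer gap, the side interval and the inner gap have log lengths
$$\log(d_1/d_2),\qquad\log(d_2/d_3),\qquad\log(d_3/d_4).$$
So both gaps have log length at least $(r-1)\log\lambda-3$, and $\|S_{n+1}\|\le\log\lambda+3$.

Next, the $G_0$-image of the part of $V_n$ to the right of $a_0$ is at least $G_0'(p)|S|/2$ long, while
$$|G_0(L_m)|\le|G_{m-1}(S)|\le 2\lambda^{1-m}G_0'(p)|S|.$$
So the poor layer of level $n+1$ has log length at least $(m-1)\log\lambda-2$. This proves the stated lower bounds, and (iv) on level $n+1$.

Both components of $V_n\setminus\{a_0\}$ are longer than $|V_n|/\ell$. Hence the components of $f(V_{n+1})\setminus\{f(0)\}$ have length ratio at most $\ell(1+\ell)^2$. By (3-1), the components of $V_{n+1}\setminus\{0\}$ have length ratio at most $(2\ell(1+\ell)^2)^{1/\ell}<2$. This is (i).

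It follows that the inner gap and the poor layer of level $n$ are longer than $|V_{n+1}|/\ell$. This gives (ii). Moreover, integrating the upper bound of Lemma 3.1(b) for $G_r$ over $V_{n+1}$ gives $\|S_{n+1}\|\le2\log(1+\ell)$.

Finally, let $\xi$ be the distance from $0$ to the outer end of $S_{n+1}$. Then
$$|S_{n+1}|\le2\xi\|S_{n+1}\|/\ell\le C\xi\,(\log\ell)/\ell .$$
So $S_{n+1}$ is far shorter than its distance to $0$. The outer gap $O$ of level $n+1$ has length at least $\xi\|O\|/(2\ell)$, so
$$|S_{n+1}|/|O|\le4\|S_{n+1}\|/\|O\|\le C/r.$$
These two bounds give (iii). ∎

**The starting condition.** We now return for a moment to the whole family $f_t$.

**Lemma 3.3.** *Let $f_{t_0}$ be conjugate to $E$, and let $\Delta$ be a neighborhood of $t_0$. Then there is a box of $E$ such that, for every sequence $(m_n)$, the construction of §2 yields a parameter $t\in\Delta$ for which (3-1) and $(H_0)$ hold.*

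**Proof.** By Lemma 2.1(b), there is an interior point $t_*$ of $\Delta$ such that $\theta(t_*)$ is mapped to the fixed point $0$ of $E$ without being equal to it. Write $f_*=f_{t_*}$. This map is conjugate to $E$, and $f_*^j(0)=q$ for some $j\ge1$, where $q\neq0$ is a repelling fixed point.

Let $\psi$ be the local inverse of $f_*$ at $q$. Work in a small neighborhood of $q$ on which $\psi$ is linearized by a $C^1$ coordinate. For $y$ in this neighborhood and $k$ large, let $y^{(k)}$ be the point near $0$ such that
$$f_*^j(y^{(k)})=\psi^k(y).$$

Choose points $y_-<q<y_+$ which are eventually mapped to a cycle of period two, and whose linearized distances to $q$ have ratio between $1/2$ and $2$. Choose also iterated preimages $z_-<q<z_+$ of $0$. There is an interval $B$ centered at $0$, independent of $k$, with two properties:

- the orbits of $y_\pm^{(k)}$ avoid $B$ at all positive times;
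- the orbits of $z_\pm^{(k)}$ avoid $B$ at all positive times until they hit $0$.

Take $k\ll k'\ll k''$, and put $V_0=(y_-^{(k)},y_+^{(k)})$. This is a nice arc, much smaller than $B$, on which (3-1) holds. As $k\to\infty$, the ratio of its two sides tends to a number between $2^{-1/\ell}$ and $2^{1/\ell}$.

Let $S_0$ and $V_1$ be the return domains of $f_*$ containing $z_+^{(k')}$ and $z_-^{(k'')}$. They lie on opposite sides of $0$, their closures miss $0$, and they shrink to $0$ as $k',k''\to\infty$.

Transfer this box to the linear model by $\pi_{t_*}$. There the intermediate iterates of $S_0$ and $V_1$ are shorter than $V_0$, and each of them has a point outside the image of $B$. So for large $k$ they all miss the image of $\frac12B$.

Now fix $k$ and $k'$, and let $k''\to\infty$. The point $\theta$ of §2 lies in the model of $V_1$, so it tends to $\theta(t_*)$. By Lemma 2.1(b), the corresponding parameter $t$ tends to $t_*$, uniformly in $(m_n)$. Hence $\pi_t^{-1}\to\pi_{t_*}^{-1}$ uniformly.

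It follows that the arcs $V_0$ and $S_0$ of $f_t$ converge to those of $f_*$, while the arc $V_1$ of $f_t$ shrinks to $0$. This gives (i), (iii) and (iv). Since $P\subset\mathcal O_0$, the set $P\setminus V_0$ avoids $\frac13B$, which gives (ii). ∎

We fix such a map $f$. By Lemma 3.2, condition $(H_n)$ holds for all $n$.

**Thin layers.** At the start, the intervals $V_n$ may shrink very fast. We show that this stops.

**Lemma 3.4.** *For large $n$, both layers of level $n$ have log length at most $Cr\log\ell$.*

**Proof.** Let $w_n$ be the larger of the two log lengths, and put $y_n=\log(|V_n|/|V_{n+1}|)$. Then $y_n\le2w_n/\ell$.

The log length of a layer of level $n+1$ equals $\log(|G_0(J)|/|G_m(J')|)$. Here $J$ is a component of $V_n\setminus\{a_0\}$, and $J'$ is the component of $V_{n+1}\setminus\{a_m\}$ on the same side.

Since $a_m\in S_{n+1}$, we have $|J'|\ge|V_{n+1}|/\ell$. Using $G_m'(p_n)=\lambda_n^{-m}G_0'(p_n)$ and the distortion bound on $V_n$, we obtain
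$$w_{n+1}\le m\log\lambda_n+y_n+C\log\ell.\tag{3-3}$$

The same distortion bound gives $|u_r'|\ge(1+\ell)^{-2}/|V_n|$ on $V_{n+1}$. Since $|x|\ge|V_{n+2}|/3$ on $S_{n+1}$, estimate (3-1) yields
$$\varphi_{n+1}'\ge\frac{|V_{n+2}|}{6\ell}\,|u_r'|.$$
Therefore
$$\log\lambda_{n+1}\le y_n+y_{n+1}+C\log\ell.\tag{3-4}$$

Combining these inequalities and using $r\ll\ell$, we get
$$y_{n+1}\le\tfrac12\max\{y_n,y_{n-1}\}+C\,\frac{r\log\ell}{\ell}.$$
So $y_n\le Cr(\log\ell)/\ell$ for large $n$. The claim now follows from (3-4) and (3-3). ∎

From now on $n$ is large and $\delta=\delta_n$. By Lemma 3.4 and (i), all points of the layers of levels $n-1,\dots,n+2$ satisfy $|x|\asymp|V_n|$. Hence
$$|J|\asymp\|J\|\,\delta\qquad\text{for intervals $J$ in these layers.}\tag{3-5}$$

**The two ends of the side branch.** Suppose that, on all large levels, the log lengths of the layers and gaps lie between $W_-$ and $W_+$.

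**Lemma 3.5.** *(a) Let $z$ belong to a layer of level $n+1$ or $n+2$ on the same side of $0$ as $S_n$. Then*
$$|u_j'(z)|\ge \frac{c\,W_-}{W_+^2\,\delta},\qquad 0\le j<m.$$

*(b) On both layers of level $n+1$,*
$$\varphi_{n+1}'\ge\frac{c\,W_-}{W_+^2\,(1+\|S_n\|)}.$$

**Proof.** Apply the lower bound of Lemma 3.1(b) to $G_j$, with $K=V_n$ and $a=a_j$. The interval $(a_j,b_+)$ contains the outer gap, so $b_+-a_j\ge cW_-\delta$. Also $a_j-z<b_+-z\le CW_+\delta$. This proves (a).

Since $\varphi_{n+1}=x_r$, we have $\varphi_{n+1}'\asymp\delta\,|u_r'|$. Thus (a) implies
$$\varphi_{n+1}'\ge cW_-/W_+^2\quad\text{on the layers of levels $n+1$, $n+2$ on the side of $S_n$.}\tag{3-6}$$
This covers the poor layer of level $n+1$.

Now let $z$ lie in the rich layer of level $n+1$. Since the side intervals alternate, $z$ is on the side of $S_{n-1}$. So (3-6), applied one level earlier, gives
$$\varphi_n'(z)\ge cW_-/W_+^2.$$
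Write $G_r=G_{r-1}\circ\varphi_n$. The points $\varphi_n(z)$ and $\varphi_n(a_r)$ belong to $S_n$, where $G_{r-1}$ has distortion at most 2. Hence
$$|u_r'(z)|=\frac{G_{r-1}'(\varphi_nz)\,\varphi_n'(z)}{|G_{r-1}(\varphi_na_r)-G_{r-1}(\varphi_nz)|}\ge\frac{\varphi_n'(z)}{2|S_n|}.$$
Since $|S_n|\asymp\|S_n\|\delta$, part (b) follows. ∎

**Proof of Theorem B.** We have $\log r\asymp R$. So by Lemma 3.2 we may take $W_-=cW$, and $\|S_n\|\le C\log\ell$. By Lemma 3.4 we may take $W_+=C(\log\ell)^2$.

Evaluating Lemma 3.5(b) at the fixed point $p_{n+1}$ gives $\lambda_{n+1}\le(\log\ell)^C$. Thus $\log\lambda_n\le CR$ for all large $n$.

We feed this back into the earlier estimates. Lemma 3.2 now gives $\|S_n\|\le CR$, and (3-3) gives $w_n\le CW$. Together with (3-5), this proves (a).

We may therefore take $W_\pm\asymp W$. Lemma 3.5(b) then shows that $\varphi_n'\ge c/(WR)$ on both layers of level $n$.

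Consider the $\varphi_n$-images of the poor layer and of the outer gap. They are the two end pieces of $S_n$, and by the last estimate each is at least $c\delta/R$ long. They miss $P$, because the poor layer and the outer gap do. The gaps on both sides of $S_n$ also miss $P$. This proves (b). ∎

We also need the sizes of the pieces in Lemma 2.3.

**Lemma 3.6.** *For large $n$, every landing interval of level $n+1$ has length at least $c\delta$. Every other piece of the rich layer of level $n+1$ has length at most $CR\delta$.*

**Proof.** The interval $E_j$ contains the $x_j$-image of the poor layer of level $n+1$. That layer has length $\asymp W\delta$, and $|u_j'|\ge c/(W\delta)$ on it by Lemma 3.5(a). So $\|E_j\|\ge c$ by (3-2).

By Theorem B(a) on level $n-1$ and by (2-2), the maps $G_j$ extend to the $cW\delta$-neighborhood of $V_n$. We apply the upper bound of Lemma 3.1(b) on this neighborhood.

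The poor layer $Q'$ of level $n$ lies to the left of every $a_j$, $0\le j\le m$, at distance at least $cW\delta$. Hence $\|x_j(Q')\|\le C$.

For $j<m$, the inner gap $I$ lies to the left of $a_j\in P$. By Theorem B(b), its distance to $a_j$ is at least $c\delta/R$. Hence
$$\|x_j(I)\|\le\log(1+CWR)+C\le CR .$$
It remains to apply (3-5). ∎

## §4. Presence of attractors.

Fix $n_0$ so large that the conclusions of §3 hold on all levels $n\ge n_0-3$. Let us call the rich layer and the two gaps of level $n$ the *rich intervals* of that level.

**Density estimates.** The first lemma says that points thrown into $V_n$ land deep with substantial probability. The second says that every rich interval throws a definite portion of its points into $V_n$. Both hold whatever the previous history of the orbit.

**Lemma 4.1.** *Let $n\ge n_0$, and let an iterate of $f$ map an interval $J$ diffeomorphically onto $V_n$. For $1\le j\le\sqrt\ell$, the portion of $J$ mapped into $V_{n+j}$ has relative length at least $c/j$.*

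**Proof.** The inverse branch $G:V_n\to J$ extends to the $cW\delta_n$-neighborhood $(b_-,b_+)$ of $V_n$. Let $y$ and $z$ be the left ends of $V_n$ and $V_{n+j}$. By Theorem B(a),
$$D=z-b_-\le CjW\delta_n .$$
Since $W\sqrt\ell\ll\ell$, we have $D<|V_{n+j}|$. Lemma 3.1(c) now gives
$$G(z)-G(y)\le Cj\,|G(V_{n+j})|.$$
The same bound holds on the right side. ∎

**Lemma 4.2.** *Let an iterate of $f$ map an interval $J$ diffeomorphically onto a rich interval $T$ of level $n\ge n_0$. Then the portion of $J$ mapped into the landing intervals of level $n$ has relative length at least $cR^{-5}$.*

**Proof.** Each endpoint of $T$ is an endpoint of $V_n$, $V_{n+1}$ or $S_n$. By Theorem B and (2-2), the inverse branch $G:T\to J$ extends to the $c\delta_n/R$-neighborhood of $T$.

By Lemma 2.3, the interval $T$ consists of landing intervals and of complementary intervals, each made of at most two other pieces. Since $1\le r\le m_{n-1}-2$, each complementary interval $X$ is adjacent to a landing interval contained in $T$.

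By Lemma 3.6, $|X|\le CR\delta_n$, and the adjacent landing interval contains an interval $Y$ of length $c\delta_n$ touching $X$. By Lemma 3.1(a), the distortion of $G$ on $X\cup Y$ is at most $CR^4$. Hence
$$|G(X)|\le CR^5\,|G(Y)|.$$
Each landing interval is used at most twice, and the lemma follows. ∎

**The random walk.** We now split every rich interval into subintervals which iterates of $f$ map diffeomorphically onto rich intervals. Countable sets are ignored. The splitting comes from Lemma 2.3 in three steps.

1. The poor layer of level $n$ splits into intervals mapped onto rich intervals of level $n-1$.

2. The interval $V_n$ is the union of the layers of levels at least $n$. We keep the rich layers and apply step 1 to the poor ones. Points of $V_{n+j}$ then end up on level at least $n+j-1$.

3. A rich interval of level $n$ consists of landing intervals and other pieces. The landing intervals are mapped onto $V_n$, and we then apply step 2. Each of the other pieces is mapped onto the inner gap or the poor layer of level $n-1$. In the latter case we then apply step 1.

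Step 3 defines a Markov map on the rich intervals. We stop it as soon as the level drops below $n_0$.

Let $n>n_0$, and let an iterate of $f$ map an interval $J$ diffeomorphically onto $V_n$. Regard $J$, with normalized Lebesgue measure, as a probability space. Apply step 2, and then iterate the Markov map. Let $N_k$ be the level reached after $k$ iterations, so that $N_0\ge n-1$.

Each itinerary of length $k$ corresponds to a subinterval of $J$ which is mapped diffeomorphically onto a rich interval of level $N_k$. So Lemmas 4.1 and 4.2 apply conditionally on any such itinerary.

**Lemma 4.3.** *There is $s>0$, depending only on $\ell$, such that with probability at least $1-e^{-s(n-1-n_0)}$ the walk never stops and $N_k\to\infty$.*

**Proof.** Condition on an itinerary of length $k$ which has not stopped. Put $X=N_{k+1}-N_k$ and $M=\lfloor\sqrt\ell\rfloor-1$. We always have $X\ge-2$.

We have $X\ge j$ if the point belongs to a landing interval and is thrown into $V_{N_k+j+1}$. By Lemmas 4.2 and 4.1,
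$$\mathbb P(X\ge j)\ge\frac{c}{R^5(j+1)},\qquad1\le j\le M.$$
Let $Y=\min(X,M)$. Then
$$\mathbb E\,Y\ \ge\ -2+\sum_{j=1}^M\mathbb P(X\ge j)\ \ge\ -2+\frac{c\,\log\ell}{(\log\log\ell)^5}\ \ge\ 1,$$
provided $\ell\ge\ell_0$.

Take $s=1/(2M^2)$. Since $|Y|\le M$,
$$\mathbb E\,e^{-sX}\le\mathbb E\,e^{-sY}\le1-s+s^2M^2=1-s/2 .$$
Hence the stopped process $e^{-sN_k}$ is a supermartingale. The probability that it ever stops is therefore at most $e^{-s(n-1-n_0)}$.

Moreover, the expectation of $e^{-sN_k}$ over the itineraries that have not stopped by time $k$ is at most $(1-s/2)^k$. This is summable, so $N_k\to\infty$ almost surely on the event that the walk never stops. ∎

**Concluding argument.** The first two assertions of Theorem A follow from Lemmas 2.1, 2.2 and 3.3. It remains to prove the third.

Suppose that the walk of a point $x$ never stops and $N_k\to\infty$. One step of the Markov map from level $N$ is a composition of branches $g_i$ and $s_i$ with $i\ge N-2$. For $i\ge n$, these are compositions of $g_n$ and $s_n$.

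So for every $n$, the orbit of $x$ eventually stays in $\mathcal O_n$. By Lemma 2.2, $\omega(x)\subset A$. Since $A$ is minimal, $\omega(x)=A$.

Now take any $n>n_0$. By Mañé's theorem, almost every point of the circle enters $V_n$. Each component $J$ of the domain of the first entry map is mapped diffeomorphically onto $V_n$. Indeed, $V_n$ is nice, so an earlier iterate of $J$ containing $0$ would lie inside $V_n$.

Applying Lemma 4.3 to each such component, we obtain
$$\operatorname{Leb}\{x\in\mathbb T:\ \omega(x)=A\}\ \ge\ 1-e^{-s(n-1-n_0)} .$$
Letting $n\to\infty$ completes the proof of Theorem A. ∎
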